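\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{rema}{Remark}[section]
\newtheorem{num}[rema]{}
\newtheorem{defi}[rema]{Definition}
\newtheorem{ques}[rema]{Question}
\theoremstyle{plain}
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Um}{\mathrm{Um}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Spec}{\mathrm{Spec}\,}
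\newcommand{\cE}{\mathcal E}

\title{\bf Stable Tameness of Polynomial Automorphisms Is Not a Geometric Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an action $\lambda\mapsto\varphi_\lambda$ of the multiplicative group on affine $20$-space whose stably tame elements can be determined exactly. If $k=\R$, or if $k$ is any field containing $\C$, then $\varphi_\lambda$ is stably tame over $k$ if and only if $\lambda$ is a square in $k$. Thus stable tameness does not descend along quadratic extensions. It is known to be a Zariski local property which can be tested at the prime ideals of a regular ring. It turns out that it is not \'etale local and cannot be tested at the maximal ideals. The same action shows that the stable tame group over $\C$ has, in every positive even degree, uncountably many rational homology classes independent of those of the general linear group. Tameness is proved by a homotopy invariance theorem. The obstructions are characteristic classes of smooth disc bundles.
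\end{abstract}

\section{Introduction}

By the theorem of Jung and Van der Kulk (\cite{Jung},\cite{vdK}), every automorphism of the affine plane over a field is tame. (Terminology is recalled in \S\ref{notation}.) Shestakov and Umirbaev \cite{SU} showed that Nagata's automorphism of three-space is not tame, although by Smith \cite{Smith} it becomes tame when one variable is added. Berson, van den Essen and Wright \cite{BEW} placed Smith's observation in a general theory. They proved that stable tameness is local for the Zariski topology on the coefficient ring, and that an automorphism over a regular ring is stably tame as soon as it is so over the residue field of every prime ideal (\cite{BEW}, Theorems 4.14 and 4.12). This reduces the subject to fields, and settles it in dimension two.

The next step would be to reduce from arbitrary fields to algebraically closed ones. We show that this is impossible. Our main result, Theorem \ref{main} (Main Theorem), produces an action $\varphi$ of $\Gm$ on $\A^{20}$, defined over $\R$, such that for $k=\R$ and for every field $k\supseteq\C$,
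$$\varphi_\lambda\text{ is stably tame over }k\iff\lambda\text{ is a square in }k.$$
So the real involution $\varphi_{-1}$ is stably tame over $\C$ but not over $\R$. The automorphism $\varphi_u$ over $\C[u,u^{-1}]$ is not stably tame, although all of its specializations to $\C$ are (Corollary \ref{cor}).

The action also bears on the $K$-theory of polynomial automorphisms, which goes back to Connell \cite{Connell} and is computed by the stable homology of the automorphism groups (see \cite{BS}, and \cite{Dot} for the infinitesimal version). Theorem \ref{homology} shows that over $\C$ this homology is much larger than that of the general linear group, even rationally, and that the new classes already lie in the tame group. In particular the Schur multiplier of the perfect group $\EA_\infty(\C)$ is not accounted for by $K_2(\C)$.

The two directions of the Main Theorem have different proofs. For tameness, we let a group $K$ of polynomial matrices act on $\A^{20}$, and prove that its null-homotopic elements act by stably tame automorphisms (Theorem \ref{homotopy}). The proof combines Smith's commutator with Quillen--Suslin patching. The group of homotopy classes in $K$ is then controlled by a theorem of Asok, Bachmann and Hopkins \cite{ABH}. For the converse, we compactify a family of automorphisms to a smooth disc bundle and evaluate characteristic classes on it. We rely here on Igusa's higher torsion \cite{Ig2} and on Rognes' calculation of the space of $h$-cobordisms \cite{Rog}.

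Several ideas in the construction come from elsewhere. Our unimodular column $\omega$ is an algebraic variant of the equivariant maps of degree one studied by Meyerhoff and Petrie \cite{MP}. Turning such a map into an exotic disc bundle is the idea of Hatcher's construction (see \cite{Ig2}, \S6). We carry it out with affine modifications \cite{KZ}. Their analogy with handle attachments is discussed in \cite{ADWW}, in connection with the recent counterexample to cancellation \cite{OA}. Lemma \ref{circle} is the topological counterpart of a formula of Bunke \cite{Bunke}.

In \S\ref{notation} we fix notation and introduce the group $K$. The quoted theorems and the technical lemmas are collected in \S\ref{prelims}. The main results are stated and proved in \S\ref{mainresults}, and \S\ref{further} records what our methods leave undecided.

\section{Notation, Terminology, and First Observations}\label{notation}

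\begin{num}[Automorphism groups] Throughout, $k$ is a field of characteristic zero. We use the notation of \cite{BEW}. For a commutative ring $R$, $\GA_n(R)$ is the automorphism group of $\A^n_R$. An {\it elementary} automorphism adds to one variable a polynomial in the others. The elementary automorphisms generate $\EA_n(R)$, and together with $\GL_n(R)$ they generate the {\it tame} group $\TA_n(R)$. We write $\varphi^{[m]}$ for $\varphi$ extended by the identity on $m$ new variables, and call $\varphi$ {\it stably tame} if some $\varphi^{[m]}$ is tame. The subscript $\infty$ denotes the union over $n$.
\end{num}

\begin{num}[Matrices]\label{matrices} The standard columns are $e_i$, the standard rows are $e_i^*$, and $e_{ij}(c)=1+ce_ie_j^*$. For an ideal $J\subseteq R$, let $\E_n(J)$ be the group generated by the $e_{ij}(c)$ with $c\in J$, and let $\E_n(R,J)$ be its normal closure in $\E_n(R)$. For $n\ge3$ one has $\E_n(R,J^2)\subseteq\E_n(J)$ (see \cite{Tits}). The kernel of the map from the Steinberg group $\St_n(R)$ to $\E_n(R)$ is $K_2(n,R)$.
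\end{num}

\begin{num}[Smith's commutator \cite{Smith}]\label{smith} Let $\sigma(u)$ be an action of the additive group on $\A^n$, and let $f$ be an invariant polynomial. On $\A^n\times\A^1$ put $\Sigma(\xi,u)=(\sigma(u)\xi,u)$ and $\varepsilon(\xi,u)=(\xi,u+f(\xi))$. Then
$$\sigma(f)^{[1]}=\Sigma^{-1}\varepsilon^{-1}\Sigma\varepsilon .$$
Hence $\sigma(f)^{[m+1]}$ is tame whenever $\Sigma^{[m]}$ is.
\end{num}

\begin{num}[The schemes $X_v$] Let $p,y,b$ be columns and $q,x$ rows, each consisting of five variables, and let $a$ be one more variable. Put
$$S=k[p,q],\qquad \delta=qp-1,\qquad A=S/\delta S,\qquad Z=\Spec A,\qquad t=xy-1 .$$
For a column $v\in S^5$, let $X_v\subset\A^{26}$ be defined by
\begin{equation}\label{eqs}\delta=t^2a,\qquad v-y=tb .\end{equation}
We write $X$ for $X_p$.
\end{num}

\begin{num}[Coordinates on $X$]\label{coords} Let $Y=\Spec k[x,y,b]=\A^{15}$. After eliminating $p=y+tb$, we see that $X$ is defined in $Y\times\A^6$ by the single equation $qp-t^2a=1$, which is affine-linear in $(q,a)$. Its coefficients generate the unit ideal, because $xp\equiv1\bmod t$. So $X$ is a torsor under a vector bundle of rank five on $Y$, and this bundle is trivial by the Quillen--Suslin Theorem \cite{Quillen}. We fix, over $\Q$, affine coordinates $z_1,\dots,z_5$ on the fibers, and identify $X$ with $\A^{20}$ by means of $(x,y,b,z)$. Since $X$ is integral and $t\ne0$ on $X$, an automorphism of $X$ is determined by its effect on $p,q,x,y$.
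\end{num}

\begin{num}[A test for tameness]\label{test} Suppose an automorphism of $X\times\A^r$ lies over a tame automorphism of $Y\times\A^r$ and transforms $(q,a)$ affine-linearly. Then it is tame. Indeed, it is the product of the automorphism of the base, extended by the identity on $z$, and an affine-linear substitution in $z$ with coefficients in the polynomial ring $k[Y\times\A^r]$. The latter is tame by Theorem \ref{algebra}(1) below.

For example, $h\in\GL_5(k)$ defines a tame automorphism $\Delta(h)$ of $X$. It multiplies $p,y,b$ on the left by $h$, multiplies $q,x$ on the right by $h^{-1}$, and fixes $a$.
\end{num}

\begin{num}[The group $K$]\label{K} If $g\in\SL_5(S)$ and $gp=v+\delta r$ with $r\in S^5$, then
\begin{equation}\label{iso}(p,q,x,y,b,a)\longmapsto(p,\,q,\,xg^{-1},\,gy,\,gb-tar,\,a)\end{equation}
is an isomorphism $X\to X_v$. For an $S$-algebra $S'$ let
$$K(S')=\{g\in\SL_5(S')\mid gp\equiv p\bmod\delta\},$$
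and let $K=K(S)$. Taking $v=p$ in (\ref{iso}) gives a homomorphism
$$\theta:K\to\GA_{20}(k).$$
An element of $K$ is {\it null-homotopic} if it equals $g(1)$ for some $g(s)\in K(S[s])$ with $g(0)=1$. These elements form a normal subgroup, and we denote the quotient by $\pi_0K$.

For $h\in\SL_5(k)$ and $g\in K$ put $g^h=h^{-1}g(hp,qh^{-1})h\in K$. Since $h$ is joined to $1$ by a matrix over $k[s]$, the elements $g^h$ and $g$ have the same class in $\pi_0K$.
\end{num}

\begin{num}[Equivariant Euler characteristics]\label{euler} Let $T$ be an $S^1$-space of finite equivariant homotopy type, such as a compact $S^1$-manifold or a smooth complex affine $\Gm$-variety. For $d\ge1$, let $\chi_d(T)$ be the alternating sum of the numbers of cells $D^i\times S^1/\mu_d$ in a finite model of $T$. This is an additive invariant of the equivariant homotopy type (\cite{tD}, Chapter IV). We need two calculations.

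First, suppose an invariant function on a smooth affine $\Gm$-variety $T$ cuts out a smooth hypersurface $T_0$. Then $\chi_d(T)=\chi_d(T\smallsetminus T_0)+\chi_d(T_0)$, because the boundary of a tubular neighborhood of $T_0$ is the product of $T_0$ with a circle carrying the trivial action.

Second, let $S(V)$ be the unit sphere of a complex representation with nonzero weights. Then $\chi_d(S(V))$ is the number of weights of absolute value $d$. Indeed, the strata on which two or more coordinates are nonzero contribute nothing, since their orbit spaces have a circle factor.
\end{num}

\section{Preliminaries}\label{prelims}

We begin with the algebraic theorems which will be quoted.

\begin{theo}\label{algebra} Let $C$ be a smooth $k$-algebra and let $C[s]=C[s_1,\dots,s_m]$.
\begin{enumerate}
\item[(1)] {\rm(Suslin \cite{Sus}, Vorst \cite{Vorst})} For $n\ge3$, every $h\in\GL_n(C[s])$ with $h(0)=1$ lies in $\E_n(C[s])$.
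\item[(2)] {\rm(Lindel \cite{Lindel})} Every finitely generated projective $C[s]$-module is extended from $C$.
\item[(3)] {\rm(Lavrenov--Sinchuk--Voronetsky \cite{LSV})} For $n\ge5$ we have $K_2(n,C[s])=K_2(n,C)$.
\end{enumerate}
\end{theo}

Write $Q=\A^5\smallsetminus0$. Let $U_\bullet=\Um_5(A[\Delta^\bullet])$ be the simplicial set of unimodular columns over the coordinate rings of the products of $Z$ with the algebraic simplices. The map $p:Z\to Q$ is an affine bundle, hence an $\A^1$-equivalence.

\begin{theo}\label{motivic}
\begin{enumerate}
\item[(1)] {\rm(Asok--Hoyois--Wendt \cite{AHW}, \S4.2)} $U_\bullet$ is weakly equivalent to the space of maps from $Z$ to $Q$ in $\A^1$-homotopy theory.
\item[(2)] {\rm(Morel \cite{Morel})} $Q\simeq S^4\wedge\Gm^{\wedge5}$ is $\A^1$-$3$-connected, and its self-maps are classified by their degree in the Grothendieck--Witt ring $GW(k)$. For $k=\R$, the rank and the signature of this degree are the topological degrees on complex and on real points, and they determine it.
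\item[(3)] {\rm(Asok--Bachmann--Hopkins \cite{ABH})} There is an exact sequence of sheaves
$$0\to\mathbf K^M_7/24\to\boldsymbol\pi_5^{\A^1}(Q)\to\mathbf{GW}^5_6 .$$
\end{enumerate}
\end{theo}

\begin{propo}\label{pizero}
\begin{enumerate}
\item[(1)] Every column in $\Um_5(A)$ which lies in the component of $p$ in $U_\bullet$ has the form $gp$ with $g\in\SL_5(S)$.
\item[(2)] The exponent of $\pi_0K$ divides $48$. If $k=\C(u)$, it divides $2$.
\end{enumerate}
\end{propo}

\begin{proof} Let $v\in\Um_5(A[s_1,\dots,s_m])$. The cokernel of $v$ is extended from $A$, so $v=hv(0)$ for an invertible matrix $h$ with $h(0)=1$. This $h$ is a product of elementary matrices, and so it lifts to $S[s_1,\dots,s_m]$. It follows that the component of $p$ in $U_\bullet$ is its orbit under the simplicial group $G_\bullet=\SL_5(S[\Delta^\bullet])$. This proves (1).

The stabilizer of $p$ is $K(S[\Delta^\bullet])$, and $G_\bullet$ is connected by Theorem \ref{algebra}(1). The homotopy sequence of the orbit map therefore exhibits $\pi_0K$ as a quotient of the group $\pi=\pi_1(U_\bullet,p)$. Since $Q$ is $3$-connected, $\pi$ may be computed in the space of pointed self-maps of $Q$. Since $Q$ is a suspension, all components of that space are equivalent. Hence
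$$\pi\cong[S^5\wedge\Gm^{\wedge5},Q]=\boldsymbol\pi_5^{\A^1}(Q)_{-5}(k).$$
Contracting Theorem \ref{motivic}(3) five times gives an exact sequence
$$K_2^M(k)/24\to\pi\to GW^0_1(k)=\Z/2\times k^*/k^{*2}.$$
So $48\pi=0$. By Milnor's exact sequence \cite{Milnor}, $K_2^M(\C(u))$ is the direct sum of $K_2^M(\C)$ and copies of $\C^*$. It is thus divisible, and $2\pi=0$ for $k=\C(u)$.
\end{proof}

For an $S$-algebra $C$, let $\cE(C)\subseteq\SL_5(C)$ be the group generated by the matrices
\begin{equation}\label{gens}1+c\,v\bigl((\beta p)\alpha-(\alpha p)\beta\bigr).\end{equation}
Here $c\in C$, while $v$ is a column and $\alpha,\beta$ are rows \emph{over $k$} with $\alpha v=\beta v=0$. These matrices fix $p$. The proof of the next lemma follows the patching method of \cite{Quillen} and \cite{Sus}.

\begin{lemma}\label{stab} If $h(s)\in\GL_5(A[s])$ satisfies $hp=p$ and $h(0)=1$, then $h\in\cE(A[s])$.
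\end{lemma}

\begin{proof} Let $f=p_1p_2p_3$. Over $A_f$ the columns $p,e_2,\dots,e_5$ form a basis. Let $x_{ij}(c)$, for $j\ge2$ and $i\ne j$, denote the elementary matrices with respect to this basis. With $w_j=p_1e_j^*-p_je_1^*$ we have
$$x_{ij}(p_1c)=1+c\,e_iw_j\quad(i\ge2),\qquad x_{1j}(p_1c)=1+c\,p\,w_j .$$
Let $C$ be a polynomial ring over $A$. It is a domain, so $C\subset C_f$. We claim that
\begin{equation}\label{roots}x_{ij}(fc)\in\cE(C)\quad\text{for all }c\in C.\end{equation}
This is clear for $i\ge2$. For $i=1$, choose $m\in\{2,3\}$ with $m\neq j$, and choose $l\notin\{1,j,m\}$. Put $v'=p_1e_1+p_je_j$ and $w'=p_me_l^*-p_le_m^*$. Then $1+cv'w'$ is a product of two matrices (\ref{gens}). Since $w_jv'=0$ and $w'e_l=p_m$, we have
$$[\,1+cv'w',\ 1+e_lw_j\,]=1+c\,p_mv'w_j .$$
Multiplying by the matrices $1+c\,p_mp_ie_iw_j$ for $i\ne1,j$ gives $x_{1j}(p_1p_mc)$. This proves (\ref{roots}).

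Next let $H(s)\in\GL_5(C[s])$ fix $p$, with $H(0)=1$. We show that
\begin{equation}\label{dilate}H(f^Ns)\in\cE(C[s])\quad\text{for all large }N.\end{equation}
In the above basis, the lower right $4\times4$ block of $H$ lies in $\E_4(C_f[s])$ by Theorem \ref{algebra}(1). So $H$ is a product of matrices $x_{ij}(c)$ with $c\in C_f[s]$. As $H(0)=1$, it is also a product of conjugates $\gamma x_{ij}(sc)\gamma^{-1}$, where each $\gamma$ is a product of matrices $x_{ij}$ over $C_f$.

Given such a $\gamma$ and an integer $M$, there is an $M'$ such that $\gamma x_{ij}(f^{M'}c)\gamma^{-1}$, for $c\in C[s]$, is a product of matrices $x_{i'j'}(f^Mc')$ with $c'\in C[s]$. This follows from the Steinberg relations by induction on the length of $\gamma$. In the one case they do not cover, the conjugation of $x_{ij}$ by $x_{ji}$, first write $x_{ij}(f^{2r}c)=[x_{il}(f^r),x_{lj}(f^rc)]$ with a third index $l\ge2$. Taking $M=1$ and using (\ref{roots}) gives (\ref{dilate}).

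Apply (\ref{dilate}) with $C=A[r,w]$ to $H(s)=h((w+s)r)\,h(wr)^{-1}$, and specialize $w$ and $s$. We find that $h(cr)h(c'r)^{-1}\in\cE(A[r])$ whenever $c,c'\in A$ are congruent modulo $f^N$. The definition of $\cE$ does not refer to a basis of $k^5$, so the same holds when $f$ is any product of three independent linear forms in $p$. These products generate the unit ideal of $A$. Write $1=\sum c_if_i^N$ accordingly, and let $c$ and $c'$ run through consecutive partial sums. The product of the resulting elements is $h(r)h(0)^{-1}=h(r)$.
\end{proof}

We turn to the topological tools. A {\it disc bundle} is a smooth bundle with structure group $\Diff(D^m)$. It is {\it linear} if it is the unit disc bundle of a vector bundle. Put $\sigma_j=(-1)^{j+1}\zeta(2j+1)/(2j)!$ for $j\geq1$.

\begin{theo}[Igusa \cite{Ig2}]\label{igusa} Consider smooth bundles $E\to B$ of compact oriented manifolds, possibly with boundary, for which $\pi_1B$ acts trivially on the homology of the fiber. They have characteristic classes $\tau_j(E)\in H^{4j}(B;\R)$, the higher Franz--Reidemeister torsion classes, with the following properties.
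\begin{enumerate}
\item[(1)] When two bundles are glued along part of their vertical boundaries, $\tau_j(E_1\cup E_2)=\tau_j(E_1)+\tau_j(E_2)-\tau_j(E_1\cap E_2)$.
\item[(2)] $\tau_j$ vanishes on linear disc bundles, and is unchanged when $E$ is replaced by an oriented linear disc bundle over $E$. Also $\tau_j(E\times S^i)=\chi(S^i)\tau_j(E)$.
\item[(3)] The circle bundle of a complex line bundle $L$ has $\tau_j=\sigma_jc_1(L)^{2j}$.
\item[(4)] Attaching fiberwise a handle whose core is the disc bundle of a vector bundle $\xi$ changes $\tau_1$ by $\pm\sigma_1p_1(\xi)$.
\end{enumerate}
\end{theo}

The vertical tangent bundle defines a fibration $\mathcal F_m\to B\Diff(D^m)\to BO(m)$, which has a section given by the linear bundles. For large $m$, the stability theorem \cite{Ig1} identifies $\mathcal F_m$ in degrees $\le5$ with the stable space of $h$-cobordisms of a point.

\begin{theo}\label{hcob} Let $m$ be large.
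\begin{enumerate}
\item[(1)] {\rm(Cerf \cite{Cerf}, B\"okstedt--Waldhausen \cite{BW})} $\mathcal F_m$ is simply connected, and $\pi_2\mathcal F_m=\Z/2$.
\item[(2)] {\rm(Rognes \cite{Rog})} The Hatcher--Waldhausen map $\pi_4(G/O)\to\pi_4\mathcal F_m$ is an isomorphism after localizing at $2$.
\end{enumerate}
\end{theo}

\begin{defi}\label{kappa} By Theorem \ref{hcob}(1) and the existence of the section, for large $m$ there is a unique class $\kappa\in H^2(B\Diff(D^m);\Z/2)$ which is nonzero on $\mathcal F_m$ and vanishes on linear bundles.
\end{defi}

Let $T$ be a compact oriented $S^1$-manifold. We write $\tau_j(T)$ for the torsion class of the associated bundle over $\CP^r$, with $r$ large. When $T$ is a disc we define $\kappa(T)$ in the same way. Let $c=c_1(L)$, where $L$ is the universal line bundle.

\begin{lemma}\label{circle} We have $\tau_j(T)=\sigma_j\bigl(\sum_d d^{2j}\chi_d(T)\bigr)c^{2j}$.
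\end{lemma}

\begin{proof} Each side is the average of its values on the double of $T$ and on $\partial T$, so we may assume that $T$ is closed. By \cite{Mayer} there is an invariant Morse function for which the isotropy group at each critical point acts trivially on the negative normal directions. It decomposes $T$ into handles $D^i\times(S^1\times_HD(U))$, where $U$ is an oriented representation of $H$. Each handle corresponds to one cell $D^i\times S^1/H$.

By Theorem \ref{igusa}, a handle with $H=S^1$ contributes nothing to $\tau_j$. A handle with $H=\mu_d$ contributes $(-1)^i$ times the torsion of the circle bundle of $L^d$, that is, $(-1)^i\sigma_jd^{2j}c^{2j}$.
\end{proof}

\begin{lemma}\label{parity} Let $T$ be a disc of large dimension with a smooth action of $S^1$. If $\tau_1(T)=\pm24\sigma_1c^2$, then $\kappa(T)=c\bmod2$.
\end{lemma}

\begin{proof} We first show that
\begin{equation}\label{lattice}\tau_1(\pi_4\mathcal F_m)\subseteq48\,\sigma_1\Z_{(2)} .\end{equation}
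The Hatcher--Waldhausen map is defined as follows (\cite{Wald}; see also \cite{Kragh}, \S9). A vector bundle $\xi$ with a fiber homotopy trivialization is sent to the family of $h$-cobordisms by which a handle with core $\xi$ differs from a handle with trivial core. By Theorem \ref{igusa}, this family has $\tau_1=\pm\sigma_1p_1(\xi)$. A generator of $\pi_4(G/O)=\Z$ maps to $24$ times a generator of $\pi_4BO$, and so has $p_1=\pm48$. Now (\ref{lattice}) follows from Theorem \ref{hcob}(2).

Let $D$ be the bundle over $\CP^2$ associated with $T$, and suppose that $\kappa(T)=0$. Since $\pi_2B\Diff(D^m)=\pi_2\mathcal F_m\oplus\pi_2BO(m)$, the restriction of $D$ to $\CP^1$ is linear. Take the fiber product of $D$ with a linear disc bundle, chosen so that the resulting disc bundle $D'$ has trivial vertical tangent bundle. Then $\tau_1(D')=\tau_1(D)$, and $D'$ is trivial over $\CP^1$.

It follows that $D'$ is pulled back from a disc bundle $D''$ over $\CP^2/\CP^1=S^4$. The vertical tangent bundle of $D''$ has $p_1=0$ and is therefore trivial. So $D''$ comes from $\pi_4\mathcal F_{m'}$, where $m'$ is its fiber dimension. Its torsion $\pm24\sigma_1$ contradicts (\ref{lattice}).
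\end{proof}

It remains to attach disc bundles to polynomial automorphisms. Their behavior at infinity can jump in a family, so we have to shrink the parameter space.

\begin{lemma}\label{uniform} Let $B$ be an irreducible complex variety. Let $F_i:B\times\C^n\to\C^{m_i}$ be finitely many morphisms, each inducing a closed embedding in $B\times\C^{m_i}$. Then there is a smooth dense Zariski open set $B^\circ\subseteq B$ with the following property.

Let $P\subset B^\circ$ and $\Lambda_i\subset\GL_{m_i}(\C)$ be compact. Then at each point of $P\times\C^n$ outside some compact set, there is a vector tangent to $\C^n$ on which all the functions $|\ell F_i|^2$, with $\ell\in\Lambda_i$, have positive derivative.
\end{lemma}

\begin{proof} Take the closure of $B\times\C^n$ in $B\times\prod\mathbb P^{m_i}$. Resolve it, without changing $B\times\C^n$, so that the boundary is a divisor with simple normal crossings. Since each $F_i$ induces a closed embedding, the boundary is, for each $i$, the preimage of the hyperplane at infinity of $\mathbb P^{m_i}$. Choose a smooth $B^\circ$ over which the resolved space and all boundary strata are smooth.

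Near a boundary point there are fiber coordinates, vanishing at that point, in which the boundary is $\xi_1\cdots\xi_l=0$. In these coordinates
$$\log|\ell F_i|^2=-\sum_{r=1}^l a_{ir}\log|\xi_r|^2+(\text{a smooth function of the point and of }\ell),$$
with all $a_{ir}>0$. The derivative along $-\sum_{r\le l}|\xi_r|\,\partial/\partial|\xi_r|$ is therefore positive near the point, uniformly for $\ell\in\Lambda_i$. The part of the boundary lying over $P$ is compact, and the lemma follows.
\end{proof}

\begin{defi}[The disc bundle of a flat family]\label{disc} Let $B$ be an irreducible complex affine variety and $M$ a compact manifold. A {\it flat family} on $M$ is a locally constant cocycle $(\gamma_{ij})$ on a finite open cover of $M$, taking finitely many values in $\GA_n(\C[B])$.

Apply Lemma \ref{uniform} to these values, and let $P\subset B^\circ$ be a compact manifold which is a deformation retract of $B^\circ$. The cocycle defines a bundle over $P\times M$ with fiber $\C^n$ and fiber charts $\zeta_i=\gamma_{ij}\zeta_j$. Choose a partition of unity $(\eta_i)$ on $M$ and put $\rho=\sum\eta_i|\zeta_i|^2$. This function is proper, and by the lemma it has no fiberwise critical points outside a compact set. So for large $N$ the set $D=\{\rho\le N\}$ is a smooth bundle over $P\times M$.

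The same applies to any convex combination of the functions covered by the lemma. Interpolating linearly between two such functions therefore gives isomorphic bundles. In particular the fibers of $D$ are discs. After shrinking $B^\circ$, the bundle $D$ depends only on the class of the cocycle, and it is compatible with restriction to $\partial M$. Its characteristic classes lie in $H^*(B^\circ\times M)$.

When $B$ is a point we also allow cocycles in the group generated by $\GA_n(\R)$ and complex conjugation. Nothing changes, since conjugation preserves the norm.
\end{defi}

\begin{num}[Two special cases]\label{special} If the cocycle is linear, then $\rho$ is a positive definite quadratic form on each fiber, so $D$ is linear.

Next let $\varphi$ be an algebraic action of $\Gm$ on $\C^n$, and let $F$ be an equivariant closed embedding of $\C^n$ in a diagonal representation. For large $N$, the set $T_\varphi=\{|F|^2\le N\}$ is a disc by Lemma \ref{uniform}. It is an $S^1$-equivariant deformation retract of $\C^n$. Suppose that $\gamma_{ij}=\varphi_{\lambda_{ij}}$ for a cocycle $(\lambda_{ij})$ of units on $B$, and let $L$ be the line bundle on $P\times M$ which this cocycle defines. A Hermitian metric on $L$ gives a global function which in each chart has the form $|\ell F(\zeta_i)|^2$, with $\ell$ ranging over a compact set. Interpolating between this function and $\rho$, we see that $D$ is the bundle with fiber $T_\varphi$ associated with the circle bundle of $L$.

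If $\varphi$ and $F$ are real, then $S^1$ and conjugation generate an action of $O(2)$ on $T_\varphi$. By the same argument, a cocycle with values in this $O(2)$ gives the associated bundle with fiber $T_\varphi$.
\end{num}

\section{The Main Results}\label{mainresults}

The following theorem is our source of tame automorphisms.

\begin{theo}[Homotopy Theorem]\label{homotopy} If $g\in K$ is null-homotopic, then $\theta(g)^{[2]}$ is tame.
\end{theo}

\begin{proof} We first reduce to two kinds of generators. Write $g=g(1)$ with $g(s)\in K(S[s])$ and $g(0)=1$. By Lemma \ref{stab}, the image of $g(s)$ over $A[s]$ lifts to some $e(s)\in\cE(S[s])$. Replacing $e(s)$ by $e(s)e(0)^{-1}$, we may assume that $e(0)=1$. Then $m(s)=e(s)^{-1}g(s)$ satisfies $m\equiv1\bmod\delta$ and $m(0)=1$.

By Theorem \ref{algebra}(1), $m(s)$ lifts to some $w(s)\in\St_5(S[s])$, and we may again assume that $w(0)=1$. The image of $w$ in $\St_5(A[s])$ lies in $K_2(5,A[s])$ and is trivial at $s=0$. By Theorem \ref{algebra}(3) it is trivial. Hence $w$ lies in the normal closure of the Steinberg generators with coefficients in $\delta S[s]$, and so $m(1)\in\E_5(S,\delta S)$. It therefore suffices to treat the generators (\ref{gens}) of $\cE(S)$ and the elements of $\E_5(S,\delta S)$.

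Consider a generator $1+cN$, where $c\in S$ and $N=v((\beta p)\alpha-(\alpha p)\beta)$. Since $Np=0$ and $N^2=0$, the formulas
$$y\mapsto(1+uN)y,\qquad b\mapsto(1+uN)b,\qquad x\mapsto x(1-uN)$$
define an additive action $\sigma(u)$ on $X$ which fixes $p,q,a$. Let $d_\alpha(u')$ be the linear action of $1+u'v\alpha$ on $Y$ given by the same formulas, and define $d_\beta(u')$ likewise. These are tame automorphisms of $Y\times\A^1$, and both fix $\alpha p$ and $\beta p$. On $Y$ we have
$$\sigma(u)=d_\alpha(u\,\beta p)\,d_\beta(-u\,\alpha p).$$
By \ref{smith}, this is tame on $Y\times\A^2$, the new variables being $u$ and $u'$. By \ref{test}, $\sigma(u)$ is tame on $X\times\A^2$. Since $c$ is invariant, a second application of \ref{smith} shows that $\theta(1+cN)^{[2]}=\sigma(c)^{[2]}$ is tame.

For the second kind, let $\sigma_{ij}(u)$ be the additive action on $X$ given by
$$y\mapsto e_{ij}(tu)y,\qquad b\mapsto b-uy_je_i,\qquad x\mapsto xe_{ij}(-tu),$$
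with $p,q,a$ fixed. It fixes the subring $\Lambda=k[p,q,t,a]$ of $k[X]$. Its action on $(x,y,u)$ is tame with one more variable, by \ref{smith} and the invariance of $t$. Its action on $b$ is elementary. As before, \ref{test} and \ref{smith} show that $\sigma_{ij}(c)^{[2]}$ is tame for every $c\in\Lambda$.

Now $\delta=t^2a$ in $\Lambda$, so \ref{matrices} gives
$$\E_5(S,\delta S)\subseteq\E_5(\Lambda,t^2\Lambda)\subseteq\E_5(t\Lambda).$$
Thus any $m\in\E_5(S,\delta S)$ is a product of matrices $e_{ij}(tc)$ with $c\in\Lambda$. The product of the corresponding automorphisms $\sigma_{ij}(c)$ has the same effect on $p,q,x,y$ as $\theta(m)$, so it equals $\theta(m)$.
\end{proof}

\begin{num}[The action]\label{action} Take $k=\R$ and consider the weights
$$V=(2,3,2,-1,-6),\qquad W=(1,6,-2,1,-6).$$
Write $\lambda^V$ and $\lambda^W$ for the corresponding diagonal matrices. Both have determinant $1$. Let $\Gm$ act on $\Spec S$ by $\lambda\cdot(p,q)=(\lambda^Vp,q\lambda^{-V})$. The column
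$$\omega=\bigl(\,q_1p_2,\ \ p_1^4q_1+p_2^3q_2,\ \ q_3,\ \ q_4,\ \ p_5\,\bigr)^{\mathrm t}$$
satisfies $\omega(\lambda\cdot(p,q))=\lambda^W\omega(p,q)$.

It is unimodular over $A$. Indeed, at a zero of $\omega$ on $Z$ we would have $p_1q_1+p_2q_2=1$ and $q_1p_2=0$. If $p_2=0$, the second entry is the unit $p_1^3$. If $q_1=0$, it is the unit $p_2^2$.

We compute the degrees of $\omega$. The complex points of $Z$ retract onto the sphere $q=\bar p^{\,\mathrm t}$, on which $\omega/|\omega|$ is an equivariant map $S(V)\to S(W)$. The degree of such a map is the ratio of the equivariant Euler classes. This ratio is $1$, since the product of the weights is $72$ in both cases. The real points of $Z$ retract onto the unit sphere $q=p^{\mathrm t}$, where $\omega=(p_1p_2,\,p_1^5+p_2^4,\,p_3,p_4,p_5)^{\mathrm t}$. Only the point $(-1,0,0,0,0)$ is sent to the negative second axis, and the local degree there is $+1$.

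By Theorem \ref{motivic} and Proposition \ref{pizero}(1), there is a matrix $g\in\SL_5(S)$ with $gp\equiv\omega\bmod\delta$. Fix one. It gives an isomorphism $X\to X_\omega$ by (\ref{iso}).

The equations (\ref{eqs}) of $X_\omega$ are preserved by the linear action
$$\lambda\cdot(p,q,x,y,b,a)=(\lambda^Vp,\ q\lambda^{-V},\ x\lambda^{-W},\ \lambda^Wy,\ \lambda^Wb,\ a).$$
We transport this action to $X=\A^{20}$ and call it $\varphi$. Explicitly,
\begin{equation}\label{phi}\varphi_\lambda=\Delta(\lambda^V)\,\theta(g_\lambda),\qquad g_\lambda=\lambda^{-V}\,g(\lambda\cdot(p,q))^{-1}\,\lambda^W\,g(p,q)\in K .\end{equation}
We also write $\varphi$ for the action on $\A^n$, $n\ge20$, which is trivial on the added variables.
\end{num}

\begin{propo}\label{compute} For every $n\ge20$ the disc $T_\varphi$ of \ref{special} has
$$\tau_j(T_\varphi)=-(2^{2j}-1)(3^{2j}-1)\,\sigma_jc^{2j}.$$
For large $n$ it has $\kappa(T_\varphi)=c\bmod2$.
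\end{propo}

\begin{proof} The disc $T_\varphi$ has the equivariant homotopy type of $X_\omega$. Compare $X_\omega$ with the linear space $\Spec\C[p,q,x,y]$, for which all $\chi_d$ vanish. In both spaces the invariant function $t$ cuts out a smooth hypersurface, and the complements of these hypersurfaces are equivariantly isomorphic.

In the linear space the hypersurface is $xy=1$, which has the equivariant homotopy type of $S(W)$. In $X_\omega$ it is given by $(p,q)\in Z$, $y=\omega$ and $x\omega=1$, with $a$ and $b$ arbitrary. This is an equivariant affine bundle over $Z$, so it has the type of $S(V)$. By \ref{euler},
$$\chi_d(X_\omega)=\chi_d(S(V))-\chi_d(S(W)).$$
This is $1$ for $d=2,3$, it is $-1$ for $d=1,6$, and it is $0$ otherwise. The first formula now follows from Lemma \ref{circle}. For $j=1$ it gives $-24\sigma_1c^2$, so the second follows from Lemma \ref{parity}.
\end{proof}

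\begin{theo}[Main Theorem]\label{main} Let $k=\R$, or let $k$ be any field containing $\C$. For $\lambda\in k^*$ the following are equivalent:
\begin{enumerate}
\item[(1)] $\lambda$ is a square in $k$;
\item[(2)] $\varphi_\lambda^{[2]}\in\TA_{22}(k)$;
\item[(3)] $\varphi_\lambda\in\GA_{20}(k)$ is stably tame.
\end{enumerate}
\end{theo}

\begin{proof} $(1)\Rightarrow(2)$. From (\ref{phi}) we have $g_{\lambda\mu}=(g_\lambda)^hg_\mu$ with $h=\mu^V\in\SL_5(k)$. By \ref{K}, the map sending $\lambda$ to the class of $g_\lambda$ is therefore a homomorphism $k^*\to\pi_0K$. Since $\Delta(\lambda^V)$ is tame, Theorem \ref{homotopy} shows that (2) holds for every $\lambda$ in its kernel.

By Proposition \ref{pizero}(2), this kernel contains all $48$th powers. For $k=\R$ and $k=\C$, these include all squares. For $k=\C(u)$, the kernel contains all squares by the same proposition. Finally let $k\supseteq\C$ be arbitrary, with $\lambda=\mu^2$. The subfield $\C(\mu)$ is either $\C$ or isomorphic to $\C(u)$, so $\varphi_\lambda^{[2]}$ is already tame over this subfield.

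$(2)\Rightarrow(3)$ is trivial.

$(3)\Rightarrow(1)$. Suppose that $\varphi_\lambda\in\TA_n(k)$. We may take $n$ as large as we wish.

First let $k\supseteq\C$. A factorization involves finitely many coefficients, so we may assume that $k$ is the function field of an irreducible complex affine variety $B$. After shrinking $B$, an element $\gamma\in\GA_n(k)$ defines a flat family on $S^1$ with holonomy $\gamma$. Let $D$ be its disc bundle, and form the slant product
$$\kappa(\gamma)=\kappa(D)/[S^1]\ \in\ \varinjlim_{B^\circ}H^1(B^\circ;\Z/2).$$
There is a flat family on a pair of pants with boundary holonomies $\gamma$, $\gamma'$ and $\gamma\gamma'$. Hence $\kappa$ is a homomorphism on $\GA_n(k)$. It vanishes on $\GL_n(k)$ by \ref{special}. It vanishes on elementary automorphisms because they are squares. So it vanishes on $\TA_n(k)$.

Let $[\lambda]\in H^1(B^\circ;\Z)$ be the class of the map $\lambda:B^\circ\to\C^*$. For $\gamma=\varphi_\lambda$, the line bundle $L$ of \ref{special} has $c_1(L)/[S^1]=\pm[\lambda]$. By Proposition \ref{compute},
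$$0=\kappa(\varphi_\lambda)=[\lambda]\bmod2 .$$
So over some $B^\circ$ the double cover obtained by adjoining $\sqrt\lambda$ is disconnected. It is then reducible as a variety, and $\lambda$ is a square in $k$.

Now let $k=\R$. An element $\gamma\in\GA_n(\R)$ commutes with complex conjugation. So we have a flat family on $S^1\times S^1$ whose holonomy is conjugation along the first factor and $\gamma$ along the second. Let $\kappa(\gamma)\in\Z/2$ be the value of $\kappa(D)$ on the fundamental class. The product of $S^1$ with a pair of pants shows that this is a homomorphism, and as before it vanishes on $\TA_n(\R)$.

If $\lambda<0$, then $\varphi_\lambda$ differs from $\varphi_{-1}$ by a square. It therefore suffices to show that $\kappa(\varphi_{-1})=1$. By \ref{special}, the disc bundle for $\varphi_{-1}$ is associated with a flat $O(2)$-bundle, with holonomies $\mathrm{diag}(1,-1)$ and $\mathrm{diag}(-1,-1)$. By Proposition \ref{compute}, the pullback of $\kappa$ to $BO(2)$ is nonzero on $BS^1$, so it is $w_2$ or $w_2+w_1^2$. Let $\alpha,\beta$ be the standard basis of $H^1(S^1\times S^1;\Z/2)$. Our plane bundle is the sum of two line bundles with classes $\beta$ and $\alpha+\beta$. Thus $w_1^2=\alpha^2=0$ and $w_2=\alpha\beta\ne0$, as required.
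\end{proof}

\begin{corol}\label{cor}
\begin{enumerate}
\item[(1)] The involution $\varphi_{-1}\in\GA_{20}(\R)$ is stably tame over $\C$ but not over $\R$.
\item[(2)] Let $R=\C[u,u^{-1}]$. The automorphism $\varphi_u\in\GA_{20}(R)$ is not stably tame. Modulo every maximal ideal of $R$ it is tame with two more variables.
\item[(3)] The same automorphism becomes stably tame over the finite \'etale extension $R[\sqrt u]$.
\end{enumerate}
\end{corol}

\begin{proof} For (1) and (2), apply the Main Theorem to the fields $\R$, $\C$ and $\C(u)$. For (3), note that $u$ is a square in every residue field of the regular ring $R[\sqrt u]$. The conclusion follows from the Main Theorem and the residue field criterion (\cite{BEW}, Theorem 4.12).
\end{proof}

By the Main Theorem, $\varphi$ gives a homomorphism $\C^*\to\TA_{22}(\C)$. The action preserves $t$ and the form $dp\wedge dq\wedge dx\wedge dy$. On $X$ this form vanishes only along $t=0$, so it is a power of $t$ times a constant volume form. Hence $\varphi_\lambda$ has Jacobian determinant one, and the image of $\C^*$ lies in $\EA_{22}(\C)$ (\cite{BEW}, Proposition 3.20).

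In the next theorem all groups are discrete. Choose a totally ordered transcendence basis of $\C$ over $\Q$. For a subset $I=\{\lambda_1<\dots<\lambda_{2j}\}$ of this basis, let $z_I\in H_{2j}(\EA_{22}(\C);\Q)$ be the class of the torus $(S^1)^{2j}$ with holonomies $\varphi_{\lambda_1},\dots,\varphi_{\lambda_{2j}}$.

\begin{theo}\label{homology} For every $j\ge1$, the images of the classes $z_I$ are linearly independent in the cokernel of
$$H_{2j}(\GL_\infty(\C);\Q)\to H_{2j}(\GA_\infty(\C);\Q).$$
Hence this cokernel has the dimension of the continuum, and so does the corresponding cokernel for $\TA_\infty(\C)$. The cokernel of $K_2(\C)\to H_2(\EA_\infty(\C);\Z)$ has the rank of the continuum.
\end{theo}

\begin{proof} Suppose that a nontrivial combination $\sum n_Iz_I$ is homologous in $\GA_n(\C)$ to a class from $\GL_n(\C)$. Rationally, homology agrees with framed bordism. So after multiplying the $n_I$ by a common positive integer, we find a compact oriented manifold $M$ with a flat $\GA_n(\C)$-bundle of the following kind. Its boundary consists of the tori, with multiplicities $n_I$, and of a manifold over which the bundle is linear.

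These data involve finitely many automorphisms. They are therefore defined over a finitely generated $\overline\Q$-subalgebra $C\subset\C$, which we take to contain the relevant $\lambda_i^{\pm1}$. Put $B=\Spec(C\otimes_{\overline\Q}\C)$. This variety is irreducible, and the $\lambda_i$ are algebraically independent units on it. We obtain a flat family on $M$ in the sense of Definition \ref{disc}. Its disc bundle $D$ satisfies
$$\tau_j(D)/[\partial M]=0\quad\text{in }H^{2j}(B^\circ;\R).$$

The linear part of $\partial M$ contributes nothing. Over the torus belonging to $I$, the line bundle of \ref{special} has $c_1(L)=\pm\sum[\lambda_i]\times\vartheta_i$, where the $\vartheta_i$ are the standard classes in $H^1$ of the torus. Thus
$$c_1(L)^{2j}/[(S^1)^{2j}]=\pm(2j)!\,[\lambda_1]\cdots[\lambda_{2j}],$$
with a sign that depends only on $j$. By Proposition \ref{compute}, the form
$$\sum_In_I\bigwedge_{\lambda\in I}\frac{d\lambda}{\lambda}$$
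is therefore exact on $B^\circ$. It is nonzero, because the $\lambda_i$ are algebraically independent, and it has logarithmic poles at infinity. Such a form is never exact \cite{Deligne}. This contradiction proves the first assertion. The others follow, since the $z_I$ come from $\EA_{22}(\C)$ and $K_2(\C)=H_2(\E_\infty(\C);\Z)$.
\end{proof}

\section{Further Remarks and Conclusions}\label{further}

Every $\varphi_\lambda$ with $\lambda\in\C^*$ factors into elementary automorphisms of $\C^{22}$. The Main Theorem shows that such a factorization can be chosen to depend rationally on $\sqrt\lambda$. It can never be chosen to depend rationally on $\lambda$, however many variables are added.

The homomorphism $\kappa$ takes values in a group of exponent two. It therefore kills the exponential of every locally nilpotent derivation. So for $k$ as in the Main Theorem and $\lambda$ not a square, $\varphi_\lambda$ is not even stably a product of exponentials and linear automorphisms.

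For the same reason, $\kappa$ cannot decide whether $\EA_\infty(k)$ is normal in $\GA_\infty(k)$, which is Question 3.14 of \cite{BEW} for fields. We have not settled this. Nor does $\kappa$ give any obstruction over $\C$. Finally, we have not tried to minimize the number $20$, but the Homotopy Theorem needs matrices of size at least five, and our construction does not reach the dimension singled out in \S5 of \cite{BEW}:

\begin{ques} Is every element of $\GA_3(k)$ stably tame? If not, does stable tameness in dimension three at least descend along field extensions?
\end{ques}

\end{document}
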